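\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\avg}{\frac1L\sum_{l=1}^L}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\soft}{soft}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The local convexity of phase retrieval through two layers of random masks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of $x\in\C^n$ from the magnitudes $|FD_lFD_l'x|$, $l=1,\dots,L$, where $F$ is the discrete Fourier transform and $D_l,D_l'$ are diagonal matrices of random phases. Such measurements can be taken with lenses and phase plates, and computed in time $O(Ln\log n)$. In simulations, cascades of masks perform like dense Gaussian matrices, for which $O(n)$ magnitudes stably determine every signal. The published guarantees for random masks lose logarithmic factors and treat one signal at a time.

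We prove that once $L$ exceeds an absolute constant, with high probability and for all $x$ at once, \emph{(a)} the amplitude loss is one-point strongly convex along lines normal to the circle of solutions, in a region of dimension-independent size, and \emph{(b)} a spectral initialization falls in this region. Gradient descent therefore recovers every signal from $O(n)$ measurements in nearly linear time, amplifying noise by an absolute constant. One layer of masks cannot do this. The same estimates show that a bounded number of masked Fourier transforms, followed by subsampling, embeds $N$ points in dimension $O(\varepsilon^{-2}\log N)$ with distortion $1+\varepsilon$, in time $O(n\log n)$ per point, for every $N$.
\end{abstract}

\section{Introduction}

Let $x\in\C^n$ be an unknown signal, observed through the entrywise magnitudes $|Ax|$ for a known $A\in\C^{m\times n}$. For a concrete example, let $x$ be an optical field. A phase plate multiplies it by a diagonal matrix $D'$, a lens applies the Fourier transform $F$, and a camera records the \emph{coded diffraction pattern} $|FD'x|$. With a second plate and a second lens, the camera records $|FDFD'x|$. In either case the data do not change under $x\mapsto e^{i\theta}x$, so we measure error by
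\[
\dist(u,x):=\min_\theta\|u-e^{i\theta}x\|.
\]
The question is how many patterns are needed to recover every $x$, stably and quickly.

The benchmark is a Gaussian matrix $A$. Then $m=O(n)$ magnitudes allow stable recovery of all signals by semidefinite programming \cite{CL}, and the same order suffices for gradient methods and alternating projections with spectral initialization \cite{CC,Wal}. However, one multiplication by $A$ costs order $n^2$ operations. Cand\`es, Li and Soltanolkotabi \cite{CLS} showed that $O(\log^4n)$ random one-layer patterns determine a fixed signal, and asked whether a number independent of the dimension is enough. Gross, Krahmer and Kueng \cite{GKK} reduced the number to $O(\log^2n)$, and showed that order $\log n$ is necessary for masks with erasures. Huang and Li \cite{HL} recently reached $O(\log n)$ and listed simultaneous recovery of all signals as open. With $O(\log n)$ patterns, Cai, Jin, Wu and Xia \cite{CJWX} proved stability for a fixed signal up to a factor $\log^2n$. Specially designed masks also achieve $O(\log n)$ patterns \cite{BCM}.

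With one layer, the logarithm is unavoidable if all signals are to be recovered stably (\S\ref{sec:ex}). Hu, Tachella, Unser and Dong \cite{HTUD} proposed placing masks in series, and found numerically that two layers already match the Gaussian model. To our knowledge, no recovery guarantee with $O(n)$ measurements has been proved for such cascades. We give one, for a bounded number of two-layer cascades.

Our strategy comes from White, Sanghavi and Ward \cite{WSW}, who studied independent Gaussian quadratic measurements. They ask for convexity only on the line from a point to its nearest solution. They establish it in a region of dimension-independent size and reach that region by a spectral method, so that the descent needs no fresh samples. Their estimates rely on independent rows, and most of our work goes into replacing that assumption. We show that the following hold with high probability:
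\begin{itemize}
\item a bounded number of two-layer cascades maps \emph{every} pair of unit vectors to a pair whose entries have a nearly Gaussian joint distribution;
\item as a result, the strategy of \cite{WSW} recovers every signal from $O(n)$ magnitudes, with dimension-free stability, at a cost of $O(n\log n)$ per iteration;
\item a cascade of bounded depth, followed by subsampling, is a Johnson--Lindenstrauss embedding of the same dimension, up to a constant, as a Gaussian one.
\end{itemize}
The closest precedent for the first item is due to Cherapanamjeri and Nelson \cite{CN}, who obtain uniform Gaussian behavior from polylogarithmically many one-layer Hadamard blocks.

The third item is a by-product, and it answers a question going back to Ailon and Chazelle \cite{AC}: can $N$ points be embedded in dimension $O(\varepsilon^{-2}\log N)$ in time $O(n\log n)$ per point, for all $N$? This is known when the target dimension is below roughly $\sqrt n$ \cite{AL,AR,JPSSS}. For much larger $N$, the constructions we know lose logarithmic factors in the dimension \cite{KW}, take polynomially more time \cite{JPSSS}, or process many points in a batch \cite{BK}.

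\section{Main results}

Throughout, $F$ is an $n\times n$ unitary matrix whose entries have modulus $n^{-1/2}$. Running times refer to the discrete Fourier transform. A \emph{mask} is a diagonal matrix with independent entries, uniform on the unit circle, and distinct masks are independent. We write $\|\cdot\|$ for the Euclidean norm, $\ip uv=\re u^*v$, and $\ph\zeta=\zeta/|\zeta|$ with $\ph0=1$. Scalar functions act entrywise, and $\circ$ is the entrywise product. The letters $C,c$ denote positive absolute constants that may change from line to line.

Let $U_l:=FD_lFD_l'$, and let $A$ be $L^{-1/2}$ times the stack of $U_1,\dots,U_L$. Then $m=Ln$ and $A^*A=I$. We observe $b=|Ax|+\nu$, where $\nu\in\mathbb R^m$ is arbitrary noise, and minimize
\[
f(u):=\tfrac12\big\||Au|-b\big\|^2,\qquad \nabla f(u):=u-A^*\big(b\circ\ph(Au)\big).
\]
The second expression is the gradient wherever $Au$ has no zero entry. A unit gradient step is the Gerchberg--Saxton iteration \cite{GS}.

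\begin{center}
\fbox{\parbox{0.92\textwidth}{\textbf{Algorithm 1.} Spectral initialization and descent.

\smallskip
\textbf{Input:} $b=|Ax|+\nu$.

\textbf{Initialize:} With $\psi(t)=1-e^{-t^2}$, form $M:=A^*\operatorname{diag}\big(\psi(\sqrt m\,b/\|b\|)\big)A$. Set $u_0=\|b\|v$, where $v$ is a unit top eigenvector of $M$.

\textbf{Descend:} $u_{k+1}=u_k-\nabla f(u_k)$.

\textbf{Output:} The last iterate.}}
\end{center}

\subsection{Recovery of All Signals}

Let $x_u$ denote a point of the circle $\{e^{i\theta}x\}$ nearest to $u$.

\begin{thm}[Strong Convexity]\label{thm:convex}
There are absolute constants $L_0,\rho_0>0$ such that, if $L_0\le L\le n$, the following holds with probability at least $1-\exp(-n^{1/4})$. For all $x$, all $\nu$, and all $u$ with $\dist(u,x)\le\rho_0\|x\|$,
\begin{equation}\label{eq:convex}
\|\nabla f(u)-(u-x_u)\|\le\tfrac34\|u-x_u\|+\|\nu\|.
\end{equation}
In particular, $\ip{\nabla f(u)}{u-x_u}\ge\frac14\|u-x_u\|^2$ when $\nu=0$.
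\end{thm}

The last inequality is an integrated form of convexity on the line from $x_u$ to $u$, and it is what the descent needs.

\begin{thm}[Main Theorem]\label{thm:main}
There are absolute constants $L_0,c_1,C_1>0$ such that, if $L_0\le L\le n$, the following holds with probability at least $1-\exp(-n^{1/4})$. For all $x\ne0$ and all $\nu$ with $\|\nu\|\le c_1\|x\|$, Algorithm 1 satisfies
\begin{equation}\label{eq:rate}
\dist(u_k,x)\le(3/4)^k\|x\|+4\|\nu\|,\qquad k\ge0.
\end{equation}
Moreover, for all $x,x'\in\C^n$,
\begin{equation}\label{eq:bilip}
C_1^{-1}\dist(x,x')\le\big\||Ax|-|Ax'|\big\|\le\dist(x,x').
\end{equation}
\end{thm}

We add some remarks.
\begin{enumerate}
\item With $L=L_0$ the number of measurements is $O(n)$, the optimal order. The signal and the noise may both depend on the masks.
\item The proof only needs $v^*Mv$ to be within a small constant of $\lambda_{\max}(M)$. The power method from a random start achieves this with high probability in $O(\log n)$ multiplications. Relative accuracy $\tau$ from exact data thus costs $O(n\log n\,\log(n/\tau))$ operations.
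\item We do not compute the constants. Our proofs would give values far larger than those seen in simulations.
\end{enumerate}

\subsection{Dimension Reduction}

Let $P$ restrict a vector to $m$ coordinates chosen uniformly without replacement, and put
\[
\Phi:=\sqrt{n/m}\;P\,FD_J\cdots FD_2\,FD_1 .
\]

\begin{thm}[Optimal fast embedding]\label{thm:jl}
There are absolute constants $J,C$ with the following property. Let $\mathcal X\subset\C^n$ be finite, $\varepsilon\in(0,1)$, $p\ge1$, and $C\varepsilon^{-2}(\log|\mathcal X|+p)\le m\le n$. With probability at least $1-e^{-p}-C\exp(-n^{1/4})$,
\[
\big|\|\Phi x\|^2-\|x\|^2\big|\le\varepsilon\|x\|^2\qquad\text{for all }x\in\mathcal X.
\]
\end{thm}

If the required $m$ exceeds $n$, the identity map serves. Applying the theorem to a $\frac14$-net of the $s$-sparse unit vectors, as in \cite{BDDW}, shows that $\Phi$ has the restricted isometry property of order $s$ and level $\varepsilon$ with $m=O(\varepsilon^{-2}s\log(en/s))$ rows, for every $s$. Ailon and Rauhut \cite{AR} obtained this order from cascades of the same type for $s$ up to about $\sqrt n$.

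In \S\ref{sec:profile} we state the Gaussian approximation and the two lemmas behind it. Theorem \ref{thm:convex} is proved in \S\ref{sec:convex} and Theorem \ref{thm:main} in \S\ref{sec:init}. In \S\ref{sec:sparse} we state the uncertainty principle that yields Theorem \ref{thm:jl}. Examples are in \S\ref{sec:ex}, and the remaining proofs are in the Appendix.

\section{Convexity}

\subsection{Gaussian Profiles}\label{sec:profile}

For unit vectors $x,h$, let $\mu_{x,h}$ be the empirical distribution on $\C^2$ of the $m$ pairs $\sqrt m\,((Ax)_i,(Ah)_i)$. Let $\mathcal N_{x,h}$ be the law of $(a^*x,a^*h)$ for a standard complex Gaussian vector $a$. We write $W_2$ for the quadratic Wasserstein distance.

\begin{thm}\label{thm:profile}
For each $\varepsilon>0$ there is $L(\varepsilon)$ such that, if $L(\varepsilon)\le L\le n$, then with probability at least $1-\exp(-n^{1/4})$,
\begin{equation}\label{eq:profile}
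W_2(\mu_{x,h},\mathcal N_{x,h})\le\varepsilon\qquad\text{for all unit }x,h\in\C^n.
\end{equation}
\end{thm}

The difficulty lies with sparse vectors. A mask acts on a $k$-sparse vector through only $k$ random phases, which gives failure probabilities like $e^{-ck}$, while there are about $e^{k\log(n/k)}$ supports. We single out families of vectors for which this mismatch does not occur at any scale.

Let $\clip_t$ be the projection of $\C$ onto the disc of radius $t$, and let $\soft_t\zeta=\zeta-\clip_t\zeta$. Both maps are $1$-Lipschitz and commute with rotations, and $\soft_s\soft_t=\soft_{s+t}$. Let $\|w\|_{(k)}$ be the largest Euclidean norm of a restriction of $w$ to at most $k$ coordinates. Put
\[
\gamma:=1/100,\qquad t_\eta:=(\eta n)^{-1/2}.
\]
Call a subset of $\C^n$ \emph{$\eta$-small} if it can be covered by $\exp(C_0\eta^{1+5\gamma}n)$ balls of radius $C_0\eta^\gamma$. Here $C_0$ is an absolute constant, large enough for the constructions in the Appendix. A subset $\T$ of the unit ball is \emph{$\delta$-tame} if
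\begin{itemize}
\item[(T1)] $\T$ is $\delta$-small;
\item[(T2)] $\soft_{t_\eta}(\T)$ is $\eta$-small for every $\eta\in[n^{-3/5},\delta]$;
\item[(T3)] $\|y\|_\infty\le n^{-1/5}$ for all $y\in\T$.
\end{itemize}
Below, $\delta_*$ is an absolute constant, small in terms of $C_0$. The ranges for $\delta$ in the next two lemmas are nonempty only for large $n$.

The first lemma is deterministic. It says that the Fourier transform of a sparse vector is nearly tame, unless the vector itself correlates with a tame one.

\begin{lem}\label{lem:dichotomy}
Let $n^{-1/20}\le\delta\le\delta_*$. There are a $\delta$-tame set $\T_1$ and a $\delta^2$-tame set $\T_2$, depending only on $F$ and $\delta$, such that every $a$ with $\|a\|\le1$ and $\|a\|_1\le\delta^2\sqrt n$ admits $Y\in\T_1$ and $q\in\T_2$ with
\[
\|Fa-Y\|^2\le\ip aq+\delta.
\]
\end{lem}

The proof (\S\ref{app:dichotomy}) combines a convex-duality decomposition, in the spirit of Gowers \cite{Gow}, with Maurey's empirical method, used as in work on restricted isometries \cite{RV,Bou}.

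The second lemma says that one mask suffices for a tame family. For $\xi>0$ define
\[
\chi(w):=\frac1n\sum_{\omega=1}^n\exp\big(i\xi\sqrt n\,\re w_\omega\big),\qquad Q(D,y):=e^{\xi^2\|y\|^2/4}\chi(FDy).
\]
A Gaussian profile corresponds to $Q=1$. We write $C_\xi$ for constants that depend only on an upper bound for $\xi$. The function $\chi$ is $\xi$-Lipschitz, so $Q(D,\cdot)$ is $C_\xi$-Lipschitz on the ball of radius $2$.

\begin{lem}\label{lem:tame}
Let $n^{-1/10}\le\delta\le\delta_*$ and $\xi>0$. Let $\T,\T'$ be deterministic $\delta$-tame sets and $D$ a mask. With probability at least $1-\exp(-n^{1/3})$, for all $y\in\T$ and $y'\in\T'$,
\[
\text{\rm(i) }|Q(D,y)-1|\le C_\xi\delta^\gamma,\qquad
\text{\rm(ii) }|\ip y{Dy'}|\le C\delta^\gamma,\qquad
\text{\rm(iii) }\|FDy\|_{(\delta n)}\le C\delta^{\gamma/4}.
\]
\end{lem}

See \S\ref{app:tame} for the proof. To sketch Theorem \ref{thm:profile}, split a vector into a flat part and a sparse part $u^\sharp$. The flat part is handled by concentration over all $L$ cascades. By (ii), the sets $D_l'^*\T_2$ are nearly orthogonal to each other, so $u^\sharp$ can correlate with only a few of them. For most $l$, Lemma \ref{lem:dichotomy} then makes $FD_l'u^\sharp$ nearly tame, and by (i) the second layer makes it Gaussian. The full proof is in \S\ref{app:profile}.

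\subsection{Convexity on Normal Lines}\label{sec:convex}

Let $\Gamma_\rho(z,w):=\rho^{-2}|z|^2\,|\ph(z+\rho w)-\ph z|^2$. Estimates of such phase differences are also central in \cite{Wal}. Since $|\ph(1+\zeta)-1|\le\big||1+\zeta|-1\big|+|\zeta|\le2|\zeta|$, we have $\Gamma_\rho\le4|w|^2$.

\begin{lem}\label{lem:phase}
There are absolute constants $\varepsilon_0,\rho_0\in(0,1)$ with the following property. If $x,h$ are unit vectors with $x^*h$ real, $W_2(\mu,\mathcal N_{x,h})\le\varepsilon_0$, and $0<\rho\le\rho_0$, then $\int\Gamma_\rho\,d\mu\le9/16$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $\mu_k,\rho_k$ with $\rho_k\to0$ and Wasserstein distance tending to $0$. Along a subsequence the correlations $x^*h$ converge to some $\beta\in[-1,1]$. We may then realize $\mu_k$ by pairs $(z_k,w_k)$ converging in $L^2$ to $(Z,W)$. Here $W=\beta Z+\sqrt{1-\beta^2}\,Z'$, with $Z,Z'$ independent standard complex Gaussians.

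As $Z\ne0$ almost surely, $\Gamma_{\rho_k}(z_k,w_k)\to(\im(\overline{\ph Z}\,W))^2$ in probability. The bounds $4|w_k|^2$ are uniformly integrable, so the expectations converge to $(1-\beta^2)/2<9/16$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Assume \eqref{eq:profile} with $\varepsilon\le\varepsilon_0$. The case $x=0$ is immediate. Otherwise rescale and replace $x$ by $x_u$, so that $\|x\|=1$ and $u=x+\rho h$ with $\|h\|=1$, $x^*h$ real and $\rho\le\rho_0$. Since $A^*A=I$,
\[
u-x-\nabla f(u)=A^*\big(|Ax|\circ(\ph(Au)-\ph(Ax))\big)+A^*\big(\nu\circ\ph(Au)\big).
\]
The second term has norm at most $\|\nu\|$. The first vanishes if $\rho=0$, and otherwise has squared norm at most $\rho^2\int\Gamma_\rho\,d\mu_{x,h}\le\frac9{16}\rho^2$.
\end{proof}

\subsection{Initialization and Gradient Descent}\label{sec:init}

We now show that $u_0$ lies in the region of convexity.

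\begin{lem}\label{lem:init}
Assume \eqref{eq:profile}. If $\|x\|=1$ and $\|\nu\|<1$, then
$\|M-\frac12I-\frac14xx^*\|_{op}\le4(\varepsilon+\|\nu\|)$.
\end{lem}

\begin{proof}
Fix a unit vector $h$. For a uniform index $i\le m$, put $(z,w)=\sqrt m\,((Ax)_i,(Ah)_i)$ and $\tilde b=\sqrt m\,b_i/\|b\|$. Then $h^*Mh=\E\,\psi(\tilde b)|w|^2$ and $\|\tilde b-|z|\|_{L^2}\le2\|\nu\|$. Couple $(z,w)$ with $(Z,W)\sim\mathcal N_{x,h}$ at $L^2$ distance at most $\varepsilon$. As $0\le\psi\le1$, $\psi$ is $1$-Lipschitz, and $\E|W|^4=2$,
\[
\big|h^*Mh-\E\,\psi(|Z|)|W|^2\big|\le2\varepsilon+\sqrt2\,(\varepsilon+2\|\nu\|).
\]
Finally, $\E e^{-|Z|^2}=\frac12$ and $\E|Z|^2e^{-|Z|^2}=\frac14$ give $\E\,\psi(|Z|)|W|^2=\frac12+\frac14|x^*h|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume \eqref{eq:profile} with $\varepsilon\le\varepsilon_0$, and let $\|x\|=1$. By Lemma \ref{lem:init}, a unit vector with $v^*Mv\ge\lambda_{\max}(M)-\varepsilon$ satisfies $|x^*v|^2\ge1-C(\varepsilon+c_1)$. Also $|\|b\|-1|\le c_1$. Choose $\varepsilon$ and $c_1\le\rho_0/4$ so small that $\dist(u_0,x)\le\rho_0$. Whenever $\dist(u_k,x)\le\rho_0$, inequality \eqref{eq:convex} gives
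\[
\dist(u_{k+1},x)\le\tfrac34\dist(u_k,x)+\|\nu\|\le\rho_0,
\]
and \eqref{eq:rate} follows by induction.

The upper bound in \eqref{eq:bilip} holds because $A$ is an isometry. For the lower bound put $\nu=|Ax'|-|Ax|$, so that $\|x'\|\le\|x\|+\|\nu\|$. If $\|\nu\|\ge c_1\|x\|$, then $\dist(x,x')\le(2/c_1+1)\|\nu\|$. Otherwise run Algorithm 1 on $b=|Ax'|$. Applying \eqref{eq:rate} to $x'$ without noise and to $x$ with noise $\nu$ gives $\dist(x,x')\le4\|\nu\|$.
\end{proof}

\subsection{The Sparse Case}\label{sec:sparse}

For sparse inputs, a single cascade is enough. Let $P_S$ denote the coordinate projection onto $S$.

\begin{thm}\label{thm:up}
Let $V=FD_1FD_2F$. There is an absolute constant $c_0>0$ such that, with probability at least $1-C\exp(-n^{1/4})$,
\begin{equation}\label{eq:up}
\|P_TVP_S\|_{op}\le C(k/n)^{c_0}\qquad\text{for all }k\ge1\text{ and all }|S|,|T|\le k.
\end{equation}
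\end{thm}

The bound contains no logarithm, so it is nontrivial up to $k=cn$. It is proved in \S\ref{app:up}. In \S\ref{app:jl} we use it to shrink the large entries of a fixed vector, while fresh masks control the small ones. This division of labor follows Krahmer and Ward \cite{KW}, and the idea of flattening repeatedly is from Ailon and Liberty \cite{AL}.

\section{Examples}\label{sec:ex}

\emph{One layer.} Let $A$ be $L^{-1/2}$ times the stack of $FD_1,\dots,FD_L$, for any diagonal matrices with entries $|d_{lj}|\le1$. Put $K=\lceil n^{1/L}\rceil-1$. Since $K^L<n$, two of the vectors $(|d_{lj}|)_{l\le L}\in[0,1]^L$ differ by at most $1/K$ in each entry. The corresponding coordinate vectors $x,x'$ have $\dist(x,x')=\sqrt2$ and $\||Ax|-|Ax'|\|\le1/K$. So \eqref{eq:bilip} with a fixed $C_1$ forces $L\ge c\log n$, and the depth in Theorem \ref{thm:main} is the least possible.

\emph{One mask in Theorem \ref{thm:up}.} Let $F$ be the discrete Fourier transform, and fix $\alpha>0$ and $k$. With probability tending to $1$, some $k$ consecutive entries of $D$ are within $\alpha$ of $1$. Let $y$ be the normalized indicator of this run. All but $\alpha^2$ of the energy of $Fy$ lies on a set $S$ of size $O_\alpha(n/k)$, and so $\|P_SFDF^*P_S\|_{op}\ge1-3\alpha$. Since $F^*$ and $F$ differ by a permutation of columns, \eqref{eq:up} fails for $FDF$.

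\emph{Other transforms.} The theorems also cover multidimensional Fourier transforms, Hadamard matrices and discrete Fresnel transforms.

\section{Appendix}

\subsection{Proofs for \S\ref{sec:profile}}

We use two standard tools. First, if $g$ is a real $K$-Lipschitz function, for the Euclidean distance, of any number of independent uniform phases, then
\begin{equation}\label{eq:conc}
\mathbb P(|g-\E g|>t)\le2\exp(-t^2/2K^2).
\end{equation}
This follows from the logarithmic Sobolev inequality on the circle \cite{Wei}, by tensorization and Herbst's argument \cite[Ch.~5]{Led}.

The second is Maurey's method. Let $\|v\|_1\le R$ and $1\le N\le n$. Then $v$ is the mean of a random vector which is either zero or $i^k\sqrt2R$ times a coordinate vector. The average $\tilde v$ of $N$ independent copies lies in a set that depends only on $R$ and $N$ and has size at most $\binom{4n+N}N\le(5en/N)^N$. Each entry of $F^*\tilde v$ is an average of $N$ independent terms bounded by $R\sqrt{2/n}$. Hence
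\begin{equation}\label{eq:maurey}
\E\|\tilde v-v\|^2\le\frac{2R^2}N,\qquad \E\|F^*(\tilde v-v)\|_4^4\le\frac{CR^4}{nN^2}.
\end{equation}
Taking $N=\lceil\eta^{1+6\gamma}n\rceil$ in the first bound shows that, for $n^{-3/5}\le\eta\le1$,
\begin{equation}\label{eq:small}
\{v:\|v\|_1\le C\eta^{4\gamma}/t_\eta\}\ \text{ is $\eta$-small.}
\end{equation}
A $1$-Lipschitz image of an $\eta$-small set is $\eta$-small. In union bounds we take the centers of the balls inside the set, which at most doubles the radius.

\subsubsection{Proof of Lemma \ref{lem:dichotomy}}\label{app:dichotomy}

Let $\mathcal E$ be the set of numbers $2^{-s}\delta\ge n^{-3/5}$ with integer $s\ge0$. Define compact convex sets
\[
\mathcal R_\eta:=\{r:\|r\|_1\le\eta^{4\gamma}/t_\eta,\ \|Fr\|_\infty\le\eta^\gamma t_\eta\},\qquad \mathcal R:=\sum_{\eta\in\mathcal E}\mathcal R_\eta.
\]
Let $r$ be the Euclidean projection of $a$ onto $\mathcal R$, and let $g=a-r$. Then $\ip rg=\max_{r'\in\mathcal R}\ip{r'}g\ge0$. Hence $\|r\|,\|g\|\le1$ and $\|g\|^2\le\ip ag$. Put $Y=Fr$ and $q=\soft_{t_{\delta^2}}g$. Then
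\[
\|Fa-Y\|^2=\|g\|^2\le\ip aq+t_{\delta^2}\|a\|_1\le\ip aq+\delta.
\]
Let $\T_1$ and $\T_2$ be the sets of all $Y$ and $q$ obtained in this way. It remains to check that they are tame.

\medskip\noindent\textbf{The set $\T_1$.} Write $r=\sum_{\eta'\in\mathcal E}r_{\eta'}$ with $r_{\eta'}\in\mathcal R_{\eta'}$. Summing geometric series gives $\|r\|_1\le C\delta^{4\gamma}/t_\delta$ and $\|Y\|_\infty\le Cn^{-3\gamma/5}n^{-1/5}$. With \eqref{eq:small}, this proves (T1) and (T3).

For (T2), fix $\eta$, write $t=t_\eta$, and let $r'=\sum_{\eta'\le\eta}r_{\eta'}$. Then
\[
\|r'\|_1\le C\eta^{4\gamma}/t,\qquad \|Y-Fr'\|_\infty\le C\eta^\gamma t\le t/2.
\]
The vectors $\soft_tY$ and $\soft_tFr'$ both vanish outside $\{j:|Y_j|>t/2\}$, which has at most $4/t^2$ elements. Their distance is therefore at most $C\eta^\gamma$. By \eqref{eq:small}, $\soft_tFr'$ ranges over an $\eta$-small set, and (T2) follows after enlarging the constant.

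\medskip\noindent\textbf{The set $\T_2$.} The support function of $\mathcal R$ at $g$ equals $\ip rg\le1$. It is the sum of the nonnegative support functions of the sets $\mathcal R_{\eta'}$, so each of those is at most $1$. The support function of an intersection of two norm balls is the infimal convolution of their support functions. Thus for every $\eta'\in\mathcal E$ we can write
\begin{equation}\label{eq:dual}
g=g'+F^*v,\qquad \|g'\|_\infty\le\eta'^{-0.54}n^{-1/2},\qquad \|v\|_1\le\eta'^{\,0.49}n^{1/2}.
\end{equation}
Taking $\eta'\in(\frac12n^{-1/2},n^{-1/2}]$ gives $\|g\|_\infty\le2n^{-0.23}+n^{-0.245}\le n^{-1/5}$, which proves (T3).

Now fix $\eta\in[n^{-3/5},\delta^2]$, write $t=t_\eta$, and take $\eta'\in(\frac12\eta^{0.9},\eta^{0.9}]$ in \eqref{eq:dual}. Then
\[
\|g'\|_\infty\le2\eta^{0.014}t\le\eta^\gamma t\le t/4,\qquad \|v\|_1\le\eta^{0.44}\sqrt n.
\]
Apply \eqref{eq:maurey} with $N=\lceil\eta^{5/4}n\rceil$. We obtain $\tilde v$, from a fixed set of size at most $\exp(C\eta^{1+5\gamma}n)$, such that $\Delta:=F^*(\tilde v-v)$ satisfies $\|\Delta\|_4^4\le C\eta^{0.26}t^2$.

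We compare $g$ with $F^*\tilde v=g-g'+\Delta$. The set $E=\{j:|g_j|>t/2\}$ has at most $4/t^2$ elements. Off $E$ we have $\soft_tg_j=0$. There $\soft_t(F^*\tilde v)_j$ has modulus at most $|\Delta_j|$, and vanishes unless $|\Delta_j|>t/4$. Hence
\[
\|\soft_tg-\soft_tF^*\tilde v\|^2\le2|E|\,\|g'\|_\infty^2+2|E|^{1/2}\|\Delta\|_4^2+16t^{-2}\|\Delta\|_4^4\le C\eta^{2\gamma}.
\]
So $\soft_{t_\eta}g$ ranges over an $\eta$-small set. The case $\eta=\delta^2$ is (T1) for $\T_2$. Since $\soft_{t_\eta}q=\soft_{t_{\delta^2}}(\soft_{t_\eta}g)$, (T2) follows as well. \qed

\subsubsection{Proof of Lemma \ref{lem:tame}}\label{app:tame}

We first show that $Q$ barely notices a perturbation with small entries.

\begin{lem}\label{lem:step}
Let $y_l,y_l'$, $l\le L$, be deterministic vectors of norm at most $2$, with $\|y_l-y_l'\|_\infty\le t\le\alpha^2\le1$. With probability at least $1-8\exp(-L\alpha^4/t^2)$,
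\[
\Big|\avg\big(Q(D_l,y_l)-Q(D_l,y_l')\big)\Big|\le C_\xi\alpha.
\]
\end{lem}

\begin{proof}
Let $B_l$ be the set where $|y_l|>t/\alpha$. It has at most $4\alpha^2/t^2$ elements, so $\|P_{B_l}(y_l-y_l')\|\le2\alpha$. Consequently $Q(D_l,P_{B_l}y_l)$ and $Q(D_l,P_{B_l}y_l')$ differ by at most $C_\xi\alpha$. Off $B_l$, both vectors are bounded by $\tau:=2t/\alpha\le2\alpha$.

Condition on the entries of each $D_l$ in $B_l$. For a uniform phase $d$ we have
\[
\E\,e^{i\re(d\zeta)}=e^{-|\zeta|^2/4}+O(|\zeta|^4),
\]
and the left side depends only on $|\zeta|$ and has modulus at most $1$. Since $\sqrt n|F_{\omega j}|=1$, the conditional mean of $Q(D_l,y_l)$ is $Q(D_l,P_{B_l}y_l)$ up to an error $C_\xi\tau^2$. The average $\frac1L\sum_lQ(D_l,y_l)$ is $C_\xi\tau/\sqrt L$-Lipschitz in the remaining phases. Apply \eqref{eq:conc} to its real and imaginary parts, with deviation $C_\xi\alpha$. The same argument applies to the $y_l'$.
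\end{proof}

Put $\eta_{-1}=\delta$ and $\eta_s=2^{-s}\delta$ for $s\ge0$, and let $S$ be the last index with $\eta_S\ge n^{-3/5}$. For $y\in\T$, set $y_{-1}=y$ and $y_s=\soft_{t_{\eta_s}}y$ for $s\ge0$. By (T3), $y_{S+1}=0$. For $-1\le s\le S$, the vector $y_s$ ranges over an $\eta_s$-small set. Moreover $y_{s+1}$ is a fixed $1$-Lipschitz function of $y_s$, and $\|y_s-y_{s+1}\|_\infty\le2t_{\eta_s}$. Define $y_s'$ likewise. In the union bounds below, $\eta=\eta_s$, and we use
\[
C_0\eta^{1+5\gamma}n\le C_0\delta_*^\gamma\,\eta^{1+4\gamma}n,\qquad \eta^{1+4\gamma}n\ge n^{0.37}.
\]

(i) Apply Lemma \ref{lem:step} with $L=1$, $t=2t_\eta$ and $\alpha=\eta^\gamma$ at each center of a cover for $y_s$. Each failure probability is at most $8\exp(-\eta^{1+4\gamma}n/4)$, which absorbs the number of centers. The Lipschitz property then gives $|Q(D,y_s)-Q(D,y_{s+1})|\le C_\xi\eta_s^\gamma$ for all $y\in\T$. Sum over $s$ and use $Q(D,0)=1$.

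(ii) We have
\[
\ip{y_s}{Dy_s'}-\ip{y_{s+1}}{Dy_{s+1}'}=\ip{y_s-y_{s+1}}{Dy_s'}+\ip{y_{s+1}}{D(y_s'-y_{s+1}')}.
\]
For fixed $y_s,y_s'$ this is a centered, $4t_\eta$-Lipschitz function of $D$. By \eqref{eq:conc}, its modulus exceeds $\eta^\gamma$ with probability at most $2\exp(-\eta^{1+2\gamma}n/32)$. Take a union bound over pairs of centers, extend to all $y,y'$ at a cost $C\eta^\gamma$, and sum over $s$.

(iii) Use (i) with $\xi=\delta^{\gamma/4}$ for the tame sets $\T$ and $i\T$. Let $X$ run over the $2n$ real and imaginary parts of the entries of $\sqrt n\,FDy$. Put $H(X)=X^2-2\xi^{-2}(1-\cos\xi X)\ge0$. As $FD$ is unitary,
\[
\frac1n\sum_XH(X)\le\|y\|^2-4\xi^{-2}\big(1-e^{-\xi^2\|y\|^2/4}\big)+C\xi^{-2}\delta^\gamma\le C\delta^{\gamma/2}.
\]
Since $X^2\le H(X)+4\xi^{-2}$, we get $\|FDy\|_{(\delta n)}^2\le C\delta^{\gamma/2}+8\delta\xi^{-2}\le C\delta^{\gamma/2}$.

The total failure probability is at most $C\log n\,\exp(-cn^{0.37})\le\exp(-n^{1/3})$. \qed

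\subsubsection{Proof of Theorem \ref{thm:profile}}\label{app:profile}

Fix $\xi\ge1$ and $\alpha\in(0,1)$. We claim that if $L\le n$ is large in terms of $\alpha$, then with the stated probability
\begin{equation}\label{eq:char}
\Big|\avg\chi(U_lu)-e^{-\xi^2\|u\|^2/4}\Big|\le C_\xi\alpha\qquad\text{for all }\|u\|\le1.
\end{equation}
Choose $\delta\le\delta_*$ with $\delta^{\gamma/2}\le\alpha$ and $2C_0\delta\le\alpha^6$. Then take $L$, and hence $n$, large in terms of $\delta$. Let $t=\delta^{-2}n^{-1/2}$, $u^\flat=\clip_tu$ and $u^\sharp=\soft_tu$. Note that $\|u^\sharp\|_1\le1/t=\delta^2\sqrt n$.

\medskip\noindent\textbf{First layer, sparse part.} Apply Lemma \ref{lem:dichotomy} to $D_l'u^\sharp$ to obtain $Y_l\in\T_1$ and $q_l\in\T_2$. For $l\ne k$, the matrix $D_l'D_k'^*$ is a mask. So Lemma \ref{lem:tame}(ii) gives $|\ip{D_l'^*q_l}{D_k'^*q_k}|\le C\delta^{2\gamma}$, simultaneously for all $u$. Therefore
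\[
\avg\|FD_l'u^\sharp-Y_l\|^2\le\Big\|\avg D_l'^*q_l\Big\|+\delta\le\big(L^{-1}+C\delta^{2\gamma}\big)^{1/2}+\delta\le C\alpha^2.
\]

\medskip\noindent\textbf{First layer, flat part.} Let $\Lambda=1/(\alpha\sqrt n)$ and $p_l=\clip_\Lambda(FD_l'u^\flat)$. For fixed $u^\flat$, each entry of $FD_l'u^\flat$ has fourth moment at most $2/n^2$. Since $|\soft_\Lambda\zeta|\le|\zeta|^2/(4\Lambda)$, the function $\frac1L\sum_l\|FD_l'u^\flat-p_l\|$ has mean at most $\alpha$. It is $t/\sqrt L$-Lipschitz in the masks, so it exceeds $2\alpha$ with probability at most $2\exp(-\alpha^2\delta^4Ln/2)$.

The possible $u^\flat$ have an $\alpha$-net of size at most $(3/\alpha)^{2n}$, and the function is $1$-Lipschitz in $u^\flat$. For large $L$, it is thus at most $3\alpha$ for all $u$, with probability at least $1-e^{-n}$. Combining the two parts,
\begin{equation}\label{eq:layer}
\avg\|FD_l'u-p_l-Y_l\|\le C\alpha.
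\end{equation}

\medskip\noindent\textbf{Second layer.} Condition on all $D_l'$. Apply Lemma \ref{lem:step} to $y_l=p_l+Y_l$ and $y_l'=Y_l$, whose entries differ by at most $\Lambda\le\alpha^2$. Here $u^\flat$ runs over the net above, and each $Y_l$ over the centers of a cover of $\T_1$. There are at most $(3/\alpha)^{2n}\exp(C_0\delta Ln)$ choices. Each fails with probability at most $8\exp(-\alpha^6Ln)$, so the total is at most $e^{-n}$. By the Lipschitz property, for all $u$,
\[
\Big|\avg\big(Q(D_l,p_l+Y_l)-Q(D_l,Y_l)\big)\Big|\le C_\xi\alpha.
\]
Lemma \ref{lem:tame}(i) gives $|Q(D_l,Y_l)-1|\le C_\xi\alpha$. With \eqref{eq:layer} we obtain $|\frac1L\sum_lQ(D_l,FD_l'u)-1|\le C_\xi\alpha$. This implies \eqref{eq:char}, because $\|FD_l'u\|=\|u\|$. The failure probability is at most $2n^2\exp(-n^{1/3})+2e^{-n}\le\exp(-n^{1/4})$.

\medskip\noindent\textbf{Conclusion.} Apply \eqref{eq:char} to $u=(\bar\zeta_1x+\bar\zeta_2h)/\xi$. It shows that the characteristic functions of $\mu_{x,h}$ and $\mathcal N_{x,h}$ differ by at most $C_\xi\alpha$ on $\{|\zeta_1|+|\zeta_2|\le\xi\}$. Both measures have second moment exactly $2$.

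We claim that this forces $W_2\le\varepsilon$ once $\xi$ is large and $C_\xi\alpha$ is small, in terms of $\varepsilon$ only. If not, take a sequence of counterexamples with $\xi\to\infty$ and $C_\xi\alpha\to0$, along which $x^*h$ converges. By L\'evy's continuity theorem, both sequences of measures converge weakly to the same Gaussian law, which also has second moment $2$. Weak convergence together with convergence of second moments is convergence in $W_2$ \cite[Theorem~6.9]{Vil}. This is a contradiction. \qed

\subsection{Proofs for \S\ref{sec:sparse}}

\subsubsection{Proof of Theorem \ref{thm:up}}\label{app:up}

Fix $\delta\in[n^{-1/20},\delta_*]$ and let $t=t_{\delta^4}$. Let $v$ range over the set $\mathcal S$ of vectors with norm at most $1$ and at most $\delta^8n$ nonzero entries. By \eqref{eq:small}, $\mathcal S$ is $\eta$-small for every $\eta\in[\delta^4,\delta^2]$. For $\eta<\delta^4$, the map $\soft_{t_\eta}$ annihilates every vector with entries bounded by $t$. Hence:
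\begin{itemize}
\item[$(*)$] a $1$-Lipschitz image of $\mathcal S$ in the unit ball, with entries bounded by $t$, is $\delta^2$-tame.
\end{itemize}
Write $Fv=w^\flat+w^\sharp$ with $w^\flat=\clip_t(Fv)$. By $(*)$, the vectors $w^\flat$ form a $\delta^2$-tame set. All estimates below hold simultaneously for $v\in\mathcal S$, outside an event of probability $C\exp(-n^{1/3})$.

Apply Lemma \ref{lem:dichotomy} to $D_2w^\sharp$ to obtain $Y\in\T_1$ and $q\in\T_2$. Use Lemma \ref{lem:tame}(iii) with $F^*,D_2^*$ in place of $F,D$, together with Lemma \ref{lem:tame}(ii). This gives
\[
\ip{D_2w^\sharp}q=\ip v{F^*D_2^*q}-\ip{D_2w^\flat}q\le\|F^*D_2^*q\|_{(\delta^2n)}+C\delta^{2\gamma}\le C\delta^{\gamma/2}.
\]
Thus $\|FD_2w^\sharp-Y\|\le C\delta^{\gamma/4}$.

Next put $y=\clip_t(FD_2w^\flat)$. At most $\delta^4n$ entries are clipped, so Lemma \ref{lem:tame}(iii) gives $\|FD_2w^\flat-y\|\le C\delta^{\gamma/2}$. Given $D_2$, the vectors $y$ form a $\delta^2$-tame set by $(*)$. Two more applications of Lemma \ref{lem:tame}(iii), now with the mask $D_1$, yield
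\[
\|Vv\|_{(\delta^8n)}\le\|FD_1y\|_{(\delta^2n)}+\|FD_1Y\|_{(\delta n)}+C\delta^{\gamma/4}\le C\delta^{\gamma/4}.
\]
Take a union bound over $\delta=(k/n)^{1/8}$ for the integers $k\in[n^{3/5},\delta_*^8n]$. Smaller $k$ follow by monotonicity, and larger $k$ by enlarging $C$. This proves \eqref{eq:up} with $c_0=\gamma/80$. \qed

\subsubsection{Proof of Theorem \ref{thm:jl}}\label{app:jl}

Let $I=\lceil2/c_0\rceil$ and $J=6I+1$. Group the cascade into $I$ blocks $VD$, one layer $FD$, and $I$ more blocks $VD$, where each $V$ is an independent copy of the matrix in Theorem \ref{thm:up}. Condition on these copies, and assume that all of them satisfy \eqref{eq:up}.

Put $p'=p+\log|\mathcal X|+\log(2J)$ and $q=p'/n\le1$. It suffices to treat one unit vector $x$ with failure probability at most $2Je^{-p'}$.

Let $G_k=\sqrt{(k/n)\log(en/k)}$, which increases in $k\le n$. Write $y\in\mathcal G(K,\rho)$ if $\|y\|_{(k)}\le KG_k+\rho$ for all $k$. Such a vector splits as $y=y'+y''$, with disjoint supports and
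\begin{equation}\label{eq:split}
\|y''\|\le2\rho,\qquad \text{the $j$th largest entry of $|y'|$ at most }2K\sqrt{\log(en/j)/n}.
\end{equation}
Indeed, let $y''$ consist of the entries whose rank $j$ satisfies $KG_j\le\rho$.

\begin{lem}\label{lem:round}
Let $V$ satisfy \eqref{eq:up}, let $y\in\mathcal G(K,\rho)$ be fixed, and let $\delta\in(0,1]$. With probability at least $1-e^{-p'}$, we have $VDy\in\mathcal G(K',\rho')$, where
\[
K'=C(K+\rho\delta^{-1/2}),\qquad \rho'=K'\sqrt q+C\rho\delta^{c_0}.
\]
\end{lem}

\begin{proof}
Let $y_1$ consist of the entries of $y''$ that exceed $\rho t_\delta$ in modulus. There are at most $4\delta n$ of them. For $k\le\delta n$, \eqref{eq:up} gives $\|VDy_1\|_{(k)}\le C\rho\delta^{c_0}$. For $k>\delta n$, we have $\|VDy_1\|_{(k)}\le2\rho\le2\rho\delta^{-1/2}G_k$.

The $j$th largest entry of $|y-y_1|$ is at most $K_1\sqrt{\log(en/j)/n}$, where $K_1=2K+\rho\delta^{-1/2}$. Fix $k$. The $k$ largest entries of $y-y_1$ have norm at most $CK_1G_k$. Let $z$ be the remainder. For a $k$-sparse unit vector $v$, \eqref{eq:up} gives $\|V^*v\|_{(j)}\le C(j/n)^{c_0}$ for all $j\ge k$. Grouping the entries of $z$ into dyadic blocks by rank,
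\[
\|z\circ V^*v\|^2\le\frac{CK_1^2}n\sum_{i\ge0:\,2^ik\le n}\log\Big(\frac{en}{2^ik}\Big)\Big(\frac{2^ik}n\Big)^{2c_0}\le\frac{CK_1^2}n.
\]
So $\ip v{VDz}$ is centered and $CK_1/\sqrt n$-Lipschitz in $D$. Apply \eqref{eq:conc} on $\frac12$-nets of the unit spheres of all supports of size $k$, which have at most $(25en/k)^k$ points in total. This gives $\|VDz\|_{(k)}\le CK_1(G_k+\sqrt q)$, with failure probability at most $2^{-k}e^{-p'}$. Sum over $k$.
\end{proof}

We always apply Lemma \ref{lem:round} with $\delta=q^{1/4}$. As the number of blocks is an absolute constant, so are all the accumulated factors.

\medskip\noindent\textbf{First $I$ blocks.} Initially $x\in\mathcal G(0,1)$. By induction, after $i$ blocks we may take $K=C^iq^{-1/8}$ and $\rho=C^i(q^{3/8}+q^{ic_0/4})$. The output $y$ therefore lies in $\mathcal G(Cq^{-1/8},Cq^{3/8})$.

\medskip\noindent\textbf{Middle layer.} The $\lceil qn\rceil$ largest entries of $y$ have norm at most $Cq^{1/3}$. The remainder $z$ thus satisfies $\|z\|_\infty\le Cq^{-1/6}/\sqrt n$. As $\|z\|\le1$, \eqref{eq:conc} shows that each entry of $w=FDz$ satisfies $\E\exp(cn|w_\omega|^2)\le2$. By convexity,
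\[
\exp\big(cn\|w\|_{(k)}^2/k\big)\le\frac1k\sum_\omega\exp(cn|w_\omega|^2),
\]
and Jensen's inequality gives $\E\|w\|_{(k)}\le CG_k$. The function $\|w\|_{(k)}$ is $\|z\|_\infty$-Lipschitz in $D$. By \eqref{eq:conc}, with probability at least $1-e^{-p'}$, for all $k$,
\[
\|w\|_{(k)}\le CG_k+Cq^{-1/6}\sqrt{(p'+\log n)/n}\le CG_k+Cq^{1/4}.
\]
Here we used $(p'+\log n)/n\le Cq\log(e/q)$. Thus $FDy\in\mathcal G(C,Cq^{1/4})$.

\medskip\noindent\textbf{Last $I$ blocks.} Now $\rho\delta^{-1/2}\le C$. After $i$ more blocks we may take $K=C^{i+1}$ and $\rho=C^{i+1}(\sqrt q+q^{ic_0/4+1/4})$. The final unit vector $y$ lies in $\mathcal G(C,C\sqrt q)$.

\medskip\noindent\textbf{Subsampling.} Split $y$ as in \eqref{eq:split}. Then
\[
\sqrt{n/m}\,\|Py''\|\le C\sqrt{p'/m},\qquad |\|y'\|^2-1|\le Cq.
\]
For a uniform index $j$, \eqref{eq:split} gives $\E\exp(cn|y_j'|^2)\le2$. Sampling without replacement does not increase the exponential moments of a sum \cite[Theorem~4]{Hoe}. So Bernstein's inequality gives
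\[
\Big|\frac nm\|Py'\|^2-\|y'\|^2\Big|\le C\sqrt{p'/m}
\]
with probability at least $1-2e^{-p'}$. Altogether, $|\|\Phi x\|^2-1|\le C\sqrt{p'/m}\le\varepsilon$. The failure probability is at most $(2I+3)e^{-p'}\le2Je^{-p'}$. \qed

\end{document}
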